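\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\d}{\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\sc Step #1.}}
\allowdisplaybreaks

\begin{document}

\title[The sharp threshold for uniqueness by noise]
{The sharp threshold for pathwise uniqueness by noise for singular stochastic PDEs}
\author{Claude}
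\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\d X+AX\,\d t=B(X)\,\d t+A^{-\delta}\,\d W$ on a separable Hilbert space, where $B:D(A^\alpha)\to D(A^{-\beta})$ is $\theta$-H\"older continuous, or only Borel if $\theta=0$. We prove pathwise uniqueness whenever $(1-\theta)(\frac12+\delta-\alpha)<1-\alpha-\beta$. If this inequality fails, equality included, and consecutive eigenvalues of $A$ have bounded ratios, we construct a drift for which even uniqueness in law fails. In particular, with a bounded measurable drift and cylindrical noise, pathwise uniqueness holds for every initial datum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper determines when the noise restores uniqueness for
\begin{equation}\label{SDE}
\d X+AX\,\d t=B(X)\,\d t+A^{-\delta}\,\d W\,,\qquad X_0=x\,.
\end{equation}
Here $A$ is a positive self-adjoint operator with compact resolvent on a Hilbert space $H$, and $W$ is a cylindrical Wiener process. The drift
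\[
B:D(A^\alpha)\to D(A^{-\beta})
\]
is locally $\theta$-H\"older continuous for some $\theta\in[0,1)$, where $\theta=0$ stands for Borel and locally bounded. The answer is the inequality
\begin{equation}\label{S}\tag{S}
\kappa:=1-\alpha-\beta-(1-\theta)h>0\,,\qquad\text{where } h:=\tfrac12+\delta-\alpha\,.
\end{equation}
It has a scaling interpretation. In a time $t$, the noise moves a mode with eigenvalue $1/t$ by $t^h$ in the norm of $D(A^\alpha)$. A displacement of this size changes the contribution of the drift by $t^{1-\alpha-\beta+\theta h}=t^{h+\kappa}$.

\subsection{Recent literature}
In finite dimensions, pathwise uniqueness for bounded measurable drifts is due to Zvonkin \cite{Zv} and Veretennikov \cite{Ver}. In Hilbert spaces, with $\alpha=\beta=0$, Da Prato and Flandoli \cite{DF} treated H\"older drifts whose components satisfy a summability condition. Da Prato, Flandoli, Priola and R\"ockner \cite{DFPR,DFPR2} treated Borel drifts with $\alpha=\beta=\delta=0$, but only for almost every initial datum with respect to a Gaussian measure. For drifts in differential form, weak uniqueness was proved by Priola \cite{Pri} for $(\alpha,\beta,\delta)=(0,\frac12,0)$ and $\theta>0$, and by Bertacco, Orrieri and Scarpa \cite{BOS} for $\beta+\delta<\frac12$ without H\"older continuity.

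Two recent works are closest to this one. Addona, Bignamini, Orrieri and Scarpa \cite{ABOS}, whose framework we adopt, prove pathwise uniqueness for \eqref{SDE} with $\theta>0$ when
\begin{equation}\label{old}
0\le\beta+\delta\le\tfrac12\,,\qquad(1-\theta)(\delta-\alpha)<\tfrac\theta2\,,\qquad
\operatorname{Tr}A^{-2\kappa+\varepsilon}<\infty\ \text{ for some }\varepsilon>0\,.
\end{equation}
If $\beta+\delta=\frac12$, they also need $\delta\geq\alpha$ and a smallness condition on $B$. Anzeletti, Butkovsky, Gerencs\'er and Shaposhnikov \cite{ABGS} use stochastic sewing in the case $\alpha=\beta=0$. They obtain pathwise uniqueness for $0\le\delta<\frac32$ and
\begin{equation}\label{old2}
\theta>\tfrac{2\delta}{1+2\delta}\ \ \text{if }\delta\le\tfrac12\,,\qquad
\theta>\tfrac12\ \ \text{if }\tfrac12\le\delta\le\tfrac34\,,\qquad
\theta>\sqrt{\delta-\tfrac12}\ \ \text{if }\delta\ge\tfrac34\,.
\end{equation}

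\subsection{Discussion on the main results}
Theorem~\ref{th:1} gives pathwise and weak uniqueness under \eqref{S}, together with strong existence for $B$ bounded and globally H\"older continuous. Theorem~\ref{th:2} gives Lipschitz dependence on the initial datum. Theorem~\ref{th:3} shows that uniqueness in law can fail as soon as $\kappa\le0$, provided that consecutive eigenvalues of $A$ have bounded ratios. For such operators, which include the usual elliptic operators on bounded domains, the following statements are therefore equivalent:
\begin{itemize}
\item pathwise uniqueness holds for every drift in the class;
\item weak uniqueness holds for every drift in the class;
\item $\kappa>0$.
\end{itemize}
Thus there is no gap between the weak and the pathwise thresholds. Such a gap does occur for distributional drifts in finite dimensions \cite{HR}.

\subsection{Main novelties}
All the conditions in \eqref{old} are replaced by $\kappa>0$, which follows from the last of them. The line $\beta+\delta=\frac12$ satisfies \eqref{S} for every $\theta>0$. Hence the smallness condition is unnecessary, which answers the question raised after \cite[Thm.~3]{ABOS}. For $\alpha=\beta=0$, condition \eqref{S} reads $\theta>\frac{2\delta-1}{2\delta+1}$. This is strictly weaker than \eqref{old2} for every $\delta$, and it puts no upper bound on $\delta$.

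For $\theta=0$, condition \eqref{S} reads $\beta+\delta<\frac12$. The choice $\alpha=\beta=\delta=0$ extends the theorems of \cite{DFPR,DFPR2} to every initial datum. Weak uniqueness on the line $\beta+\delta=\frac12$ without H\"older continuity is listed as open in \cite{ABOS}, and Theorem~\ref{th:3} disproves it for bounded Borel drifts.

\subsection{Applications}
For the heat equation in dimension $d$ with a drift from $L^2$ to $L^2$, some colour of the noise gives uniqueness for all drifts if and only if $\theta>1-\frac4d$. With space-time white noise in dimension one, drifts $A^\beta F$ are admissible if and only if $\beta<\frac{1+\theta}2$. H\"older perturbations of the three-dimensional Navier--Stokes equations are covered without hyperviscosity if $\theta>\frac23$.

\subsection{Technical strategy}
As in \cite{ABOS}, we work with finite-dimensional Kolmogorov equations and the It\^o--Tanaka trick of \cite{FGP,DF}. Our goal is a dimension-free $L^2$ bound on the Jacobian of the flow. Three ingredients replace the Schauder estimates.

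First, we differentiate the solution of the Kolmogorov equation in one direction at a time, by resampling the noise in that direction while leaving the drift untouched. This is related to the coupling method of \cite{PW} and to the reduction to the one-dimensional heat equation in \cite{KP}.

Second, mixed second derivatives are estimated only in mean square along trajectories, as quadratic variations. This produces Hilbert--Schmidt norms directly, so that no trace condition arises.

Third, these bounds concern a direction transported by $e^{-tA}$, whereas the Jacobian rotates randomly. We pass from the former to the latter by a dyadic expansion in time, in the spirit of stochastic sewing \cite{Le}.

To approximate Borel drifts we use the time-shifted Girsanov method of \cite{MRS}. The counterexample is a chain of modes, each of which copies the sign of a faster one. Peano-type examples for finite chains appear in \cite{CM}. When $\kappa=0$, every link of our chain errs with a probability that does not decay. The errors are corrected by averaging in time, as in von Neumann's majority scheme \cite{vN}.

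\subsection{Structure of the paper}
Section~\ref{sec:main} contains the assumptions and the statements. The dimension-free estimates are proved in Section~\ref{sec:kolm}, and the three theorems in Section~\ref{sec:proofs}. Section~\ref{sec:ex} is devoted to examples.

\section{Assumptions and main results}\label{sec:main}
\subsection{Notation}
The norm and the scalar product of $H$ are $|\cdot|$ and $(\cdot,\cdot)$, and $|\cdot|_\HS$ is the Hilbert--Schmidt norm. For $\varsigma\in\R$ we write $\|v\|_\varsigma:=|A^\varsigma v|$ for the norm of $D(A^\varsigma)$, and $\|Z\|_{2,\varsigma}:=(\E\|Z\|_\varsigma^2)^{1/2}$ for a random variable $Z$. We set
\[
W_A(t):=\int_0^te^{-(t-s)A}A^{-\delta}\,\d W_s\,.
\]
Let $\theta\in[0,1)$. A Borel map $B:D(A^\alpha)\to D(A^{-\beta})$ \emph{has size $K$} if
\[
\|B(x)\|_{-\beta}\le K\,,\qquad\|B(x)-B(y)\|_{-\beta}\le2K\|x-y\|_\alpha^\theta\qquad\forall\,x\neq y\,.
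\]
For $\theta=0$ the second bound follows from the first. We write $B\in\cC^\theta_b$ if $B$ has size $K$ for some $K$. We write $B\in\cC^\theta_{\rm loc}$ if the two bounds hold on every ball of $D(A^\alpha)$, with $K$ depending on the ball.

\subsection{Assumptions}
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $H$ is a real separable Hilbert space, $A$ is self-adjoint, and $Ae_k=\lambda_ke_k$ for an orthonormal basis $(e_k)_{k\ge1}$, with $0<\lambda_1\le\lambda_2\le\dots\to\infty$.
\item\label{H2} $\alpha,\beta\ge0$, $\delta\in\R$, $\theta\in[0,1)$, and $W_A$ has continuous paths in $D(A^\alpha)$.
\end{enumerate}
The continuity in \ref{H2} holds if $\operatorname{Tr}A^{-2h+\eta}<\infty$ for some $\eta>0$, which is the assumption made in \cite{ABOS}; see \cite[Ch.~5]{DZ}. It forces $\operatorname{Tr}A^{-2h}<\infty$, so that $h>0$. Hence \eqref{S} implies $\alpha+\beta<1$. We shall also use \eqref{S} in the equivalent form
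\[
a+\beta<\tfrac{1+\theta}2\,,\qquad\text{where } a:=\theta\alpha+(1-\theta)\delta\,.
\]

\subsection{Main results}
\begin{defn}
A \emph{solution} of \eqref{SDE} with initial datum $x\in H$ is a pair $(X,W)$, defined on a filtered probability space, with the following properties. The process $W$ is a cylindrical Wiener process for the filtration $(\cF_t)$. The process $X$ is adapted, with paths in $C([0,\infty);H)\cap C((0,\infty);D(A^\alpha))$, and in $C([0,\infty);D(A^\alpha))$ if $x\in D(A^\alpha)$. Finally, almost surely,
\[
X_t=e^{-tA}x+\int_0^te^{-(t-s)A}B(X_s)\,\d s+W_A(t)\qquad\forall\,t\ge0\,,
\]
with a Bochner integral in $H$. The solution is \emph{strong} if $X$ is adapted to the augmented filtration of $W$.

\emph{Pathwise uniqueness} means that two solutions with the same $x$, filtration and $W$ are indistinguishable. \emph{Weak uniqueness} means that two solutions with the same $x$, possibly on different spaces, have the same law on $C([0,\infty);H)$.
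\end{defn}

\begin{theorem}[Uniqueness]\label{th:1}
Assume \ref{H1}, \ref{H2} and \eqref{S}. If $B\in\cC^\theta_{\rm loc}$, then pathwise and weak uniqueness hold for every $x\in D(A^\alpha)$. If $B\in\cC^\theta_b$, then both hold for every $x\in H$, and a strong solution exists.
\end{theorem}

\begin{theorem}[Continuous dependence]\label{th:2}
Assume \ref{H1}, \ref{H2}, \eqref{S} and $B\in\cC^\theta_b$. Let $T>0$ and
\begin{equation}\label{range}
a-\tfrac{1+\theta}2<\varsigma<\tfrac{1+\theta}2-\beta\,.
\end{equation}
There is $C>0$ such that any two solutions $(X,W)$ and $(Y,W)$, with initial data $x,y\in H$ such that $x-y\in D(A^\varsigma)$, satisfy
\[
\sup_{t\le T}\|X_t-Y_t\|_{2,\varsigma}\le C\|x-y\|_\varsigma\,.
\]
\end{theorem}

\begin{theorem}[Non-uniqueness]\label{th:3}
Assume \ref{H1}, \ref{H2} and $\sup_k\lambda_{k+1}/\lambda_k<\infty$. If \eqref{S} fails, then there is $B\in\cC^\theta_b$ such that \eqref{SDE}, with $x=0$, has two strong solutions with different laws.
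\end{theorem}

\begin{remark}
The range \eqref{range} contains $-\beta$, as well as every exponent allowed in \cite[Thm.~2]{ABOS}. The drift in Theorem~\ref{th:3} is large, and it is discontinuous when $\theta=0$. We do not decide what happens at $\kappa=0$ for small drifts, or for continuous drifts when $\theta=0$.
\end{remark}

\section{The Kolmogorov equation}\label{sec:kolm}
In this section we assume \ref{H1}, \ref{H2} and \eqref{S}, and we work in $H_n:=\operatorname{span}\{e_1,\dots,e_n\}$. The orthogonal projection onto $H_n$ is $P_n$. We keep the symbols $A$ and $W$ for their projections, and we set $\sigma:=A^{-\delta}$.

Let $b\in C_b^\infty(H_n;H_n)$ have size $K$. Let $X_{s,t}(x)$ be the flow of
\begin{equation}\label{SDEn}
\d X=(-AX+b(X))\,\d t+\sigma\,\d W\,,
\end{equation}
and set
\[
J_{s,t}(x):=DX_{s,t}(x)\,,\qquad\Delta_{s,t}(x):=J_{s,t}(x)-e^{-(t-s)A}\,.
\]
These random fields are independent of $\cF_s$, and their laws depend on $(s,t)$ only through $t-s$.

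Fix an exponent $p$ with
\begin{equation}\label{p}
\max\{a,-\beta\}<p<\tfrac{1+\theta}2-\beta\,.
\end{equation}
If $\theta>0$, set $\gamma:=\frac{1+\theta}2$. If $\theta=0$, fix $\gamma<\frac12$ with $2\gamma-p-\beta>\frac12$. In both cases
\begin{equation}\label{eps}
\epsilon:=\gamma-p-\beta>0\,,\qquad\gamma+\epsilon>\tfrac12\,,\qquad\|e^{-tA}v\|_p\le Ct^{-p-\beta}\|v\|_{-\beta}\,.
\end{equation}
The constants $c,C,T_0,T_1$ depend only on $\alpha,\beta,\delta,\theta,\lambda_1,p,\gamma$ and $K$. They do not depend on $n$ or on the derivatives of $b$.

For $\lambda\in\{2^j\lambda_1:j\ge0\}$, let $V_\lambda:=\operatorname{span}\{e_k:k\le n,\ \lambda\le\lambda_k<2\lambda\}$.

\begin{lemma}\label{lem:sum}
Let $\ell>0$, and let $\mathcal T$ be a linear map from $H_n$ to a normed space. Suppose that $\|\mathcal Tv\|\le(\ell\wedge\lambda^{-1})^\gamma\lambda^a|v|$ for all $\lambda$ and all $v\in V_\lambda$. Then
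\[
\|\mathcal Tv\|\le C\min\{\ell^\gamma\|v\|_p\,,\ \ell^\epsilon\|v\|_{-\beta}\}\qquad\forall\,v\in H_n\,.
\]
\end{lemma}
\begin{proof}
Decompose $v$ along the spaces $V_\lambda$. Then use $(\ell\wedge\lambda^{-1})^\gamma\le\min\{\ell^\gamma,\ell^\epsilon\lambda^{-p-\beta}\}$ and $\sum_\lambda\lambda^{a-p}\le C$.
\end{proof}

\subsection{The Ornstein--Uhlenbeck semigroup}
Let $R_t$ be the transition semigroup of \eqref{SDEn} with $b=0$, and let $\mathcal L_0$ be its generator. Let $\mathcal N$ be a standard Gaussian vector in $H_n$ and $Q_t:=\frac12A^{-1-2\delta}(I-e^{-2tA})$. For a bounded function $\varphi$ with values in a Euclidean space,
\[
DR_t\varphi(x)v=\E\big[\varphi(e^{-tA}x+Q_t^{1/2}\mathcal N)\,(\Gamma_tv,\mathcal N)\big]\,,\qquad\Gamma_t:=Q_t^{-1/2}e^{-tA}\,.
\]
The operator $\Gamma_t$ is diagonal. Since $e^{2y}-1\ge2ye^y$ for $y\geq0$, its entries are at most $t^{-1/2}\lambda_k^\delta e^{-t\lambda_k/2}$. The Cauchy--Schwarz and Bessel inequalities give, respectively,
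\begin{equation}\label{OU1}
|DR_t\varphi(x)v|\le t^{-1/2}\|e^{-tA/2}v\|_\delta\|\varphi\|_\infty\,,\qquad
|DR_t\varphi(x)\sigma|_\HS\le t^{-1/2}\|\varphi\|_\infty\,.
\end{equation}
Since $DR_t\varphi\,v=R_{t/2}[DR_{t/2}\varphi\,e^{-tA/2}v]$, the two bounds combine to give
\begin{equation}\label{OU2}
|D^2R_t\varphi(x)[v,\sigma\,\cdot\,]|_\HS\le2t^{-1}\|v\|_\delta\|\varphi\|_\infty\,.
\end{equation}

\subsection{Directional estimates}
For $T\in(0,1]$ we define the $H_n$-valued functions
\[
f_t(x):=e^{-(T-t)A}A^{-\beta}b(x)\,,\qquad u(s,x):=\E\int_s^Tf_t(X_{s,t}(x))\,\d t\,.
\]
Then $|f_t|\le K$ and $|f_t(x)-f_t(y)|\le2K\|x-y\|_\alpha^\theta$. The function $u$ has bounded space derivatives of all orders, and it is a classical solution of
\begin{equation}\label{kolm}
\partial_tu+\mathcal L_0u+Du\,b+f=0\,,\qquad u(T,\cdot)=0\,.
\end{equation}
Replacing $T$ by $T-s$ reduces any estimate at time $s$ to one at time $0$.

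\begin{proposition}\label{prop:dir}
There is $T_0\in(0,1]$ such that the following holds for $T\le T_0$, $s\in[0,T]$ and $x\in H_n$. If $v\in V_\lambda$ and $L:=(T-s)\wedge\lambda^{-1}$, then
\begin{align}
|Du(s,x)v|&\le CL^{\frac{1+\theta}2}\lambda^a|v|\,,\label{D1}\\
|D^2u(s,x)[v,v]|&\le CL^{\frac\theta2}\lambda^{a+\delta}|v|^2\qquad\text{if }\theta>0\,.\label{D2}
\end{align}
Moreover, $|Du(s,x)v|\le\|v\|_{-\beta}$ for all $v\in H_n$.
\end{proposition}
\begin{proof}
Let $G<\infty$ be the best constant such that $|Du(s,x)v|\le G\|v\|_{-\beta}$ for all $s,x,v$. Take $s=0$ and $v\in V_\lambda$ with $|v|=1$. Write $X_t:=X_{0,t}(x)$, $v_t:=e^{-tA}v$, and
\begin{equation}\label{Psi}
\Psi_t(\rho):=f_t(X_t+\rho v_t)-f_t(X_t)+Du(t,X_t+\rho v_t)\big[b(X_t+\rho v_t)-b(X_t)\big]
\end{equation}
for $\rho\in\R$. Then
\begin{equation}\label{Psibound}
|\Psi_t(\rho)|\le2K(1+G)|\rho|^\theta\|v_t\|_\alpha^\theta\le C(1+G)|\rho|^\theta\lambda^{\theta\alpha}e^{-\theta\lambda t}\,.
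\end{equation}

Let $w$ be a real Brownian motion independent of $W$, and let $k_t:=A^\delta v_t$. Define
\[
\xi_t:=\int_0^t\frac{(k_r,\d W_r)}{|k_r|^2}\,,\qquad\xi_t':=\int_0^t\frac{\d w_r}{|k_r|}\,,\qquad\Sigma_t:=\int_0^t\frac{\d r}{|k_r|^2}\,.
\]
Both $\xi_t$ and $\xi'_t$ are centred Gaussian variables with variance $\Sigma_t$. Since $|k_r|\le C\lambda^\delta e^{-\lambda r}$, we have $\Sigma_t\ge c\lambda^{-2\delta}te^{\lambda t}$. The process $Y_t:=X_t+(\rho+\xi'_t-\xi_t)v_t$ solves
\[
\d Y=(-AY+b(X))\,\d t+\sigma\,\d W'\,,\qquad
\d W':=\d W+\frac{k}{|k|}\Big(\d w-\frac{(k,\d W)}{|k|}\Big)\,,
\]
and $W'$ is a Brownian motion in $H_n$ by L\'evy's theorem. We apply It\^o's formula to $u(t,Y_t)$, use \eqref{kolm}, and subtract the definition of $u(0,x)$. This gives
\[
u(0,x+\rho v)-u(0,x)=\int_0^T\E\,\Psi_t(\rho+\xi'_t-\xi_t)\,\d t\,.
\]

The random function $\Psi_t$ has bounded derivatives, and $\xi'_t$ is independent of $(\Psi_t,\xi_t)$. We may thus differentiate $i\in\{1,2\}$ times at $\rho=0$ and integrate by parts in $\xi'_t$. With $\mathrm{He}_1(y)=y$ and $\mathrm{He}_2(y)=y^2-1$, we obtain
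\[
\partial_\rho^iu(0,x+\rho v)\big|_{\rho=0}=\int_0^T\Sigma_t^{-i/2}\,\E\big[\mathrm{He}_i(\Sigma_t^{-1/2}\xi'_t)\,\Psi_t(\xi'_t-\xi_t)\big]\,\d t\,.
\]
By \eqref{Psibound}, the norm of the right-hand side is at most
\[
C(1+G)\lambda^{\theta\alpha}\int_0^T\Sigma_t^{\frac{\theta-i}2}\,\d t
\le C(1+G)\lambda^{a+(i-1)\delta}\int_0^Tt^{\frac{\theta-i}2}e^{-\lambda t/2}\,\d t\,.
\]
This proves \eqref{D1} and \eqref{D2} with an additional factor $1+G$. Since $\gamma\le\frac{1+\theta}2$, Lemma~\ref{lem:sum} then gives $G\le C(1+G)T^\epsilon$. Hence $G\le1$ if $T_0$ is small.
\end{proof}

\subsection{Mixed second derivatives}
Set $S_t(x,v):=D^2u(t,x)[v,\sigma\,\cdot\,]$, a linear operator on $H_n$, and
\[
\cQ_{s,t}(x,v)^2:=\E\int_s^t\big|S_r\big(X_{s,r}(x),e^{-(r-s)A}v\big)\big|_\HS^2\,\d r\,.
\]

\begin{proposition}\label{prop:Q}
Let $0\le s<t\le T\le T_0$. Set $\ell:=T-s$ if $\theta>0$, and $\ell:=t-s$ if $\theta=0$. Then
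\[
\cQ_{s,t}(x,v)\le C\min\{\ell^\gamma\|v\|_p\,,\ \ell^\epsilon\|v\|_{-\beta}\}\qquad\forall\,x,v\in H_n\,.
\]
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:sum} and a time shift, it is enough to prove
\begin{equation}\label{Qband}
\cQ_{0,t}(x,v)\le C(\ell\wedge\lambda^{-1})^\gamma\lambda^a\qquad\text{for }v\in V_\lambda\,,\ |v|=1\,.
\end{equation}
We keep the notation $X_r$, $v_r$ and $\Psi_r$ of the previous proof, now with $G\le1$.

\step1 Let $\theta>0$. We may take $t=T$, and we set $L:=T\wedge\lambda^{-1}$. Define
\[
U^\rho_r:=u(r,X_r+\rho v_r)\,,\qquad m^\rho_r:=Du(r,X_r+\rho v_r)\sigma\,.
\]
By It\^o's formula and \eqref{kolm},
\[
\d U^\rho_r=-\big(f_r(X_r)+\Psi_r(\rho)\big)\,\d r+m^\rho_r\,\d W_r\,,\qquad U^\rho_T=0\,.
\]
For $\rho>0$, let $\nabla$ be one of the two differences $\nabla_1U:=U^\rho-U^0$ and $\nabla_2U:=U^{2\rho}-2U^\rho+U^0$. Both cancel the term $f_r(X_r)$. Hence It\^o's formula for $|\nabla U|^2$, together with \eqref{Psibound}, gives
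\[
\|\nabla m\|^2:=\E\int_0^T|\nabla m_r|_\HS^2\,\d r\le2\,\E\int_0^T|\nabla U_r|\,|\nabla\Psi_r|\,\d r
\le C\rho^\theta\lambda^{\theta\alpha}L\,\|\nabla U\|_\infty\,.
\]
By Proposition~\ref{prop:dir}, $\|\nabla_1U\|_\infty\le C\rho L^\gamma\lambda^a$ and $\|\nabla_2U\|_\infty\le C\rho^2L^{\theta/2}\lambda^{a+\delta}$. With $\rho_j:=2^{-j}L^{1/2}\lambda^{-\delta}$ we deduce that
\[
\frac{\|m^{\rho_0}-m^0\|}{\rho_0}\le CL^\gamma\lambda^a\,,\qquad
\frac{\|m^{2\rho_j}-2m^{\rho_j}+m^0\|}{\rho_j}\le C2^{-j\theta/2}L^\gamma\lambda^a\,.
\]
Telescoping the difference quotients yields
\[
S_r(X_r,v_r)=\partial_\rho m^\rho_r\big|_{\rho=0}
=\frac{m_r^{\rho_0}-m_r^0}{\rho_0}-\sum_{j\ge1}\frac{m_r^{2\rho_j}-2m_r^{\rho_j}+m_r^0}{2\rho_j}\,,
\]
and \eqref{Qband} follows.

\step2 From now on $\theta=0$, so that $a=\delta$. Set
\[
\phi_r:=|S_r(\cdot,v_r)|_\HS^2\,,\qquad\omega_s:=\lambda^\delta|v_s|\,,
\]
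and note that $\|v_r\|_\delta\le C\omega_s$ for $r\ge s$. In this step we prove the Gaussian estimate
\begin{equation}\label{gauss}
\sup_{y\in H_n}\int_s^tR_{r-s}\phi_r(y)\,\d r\le C(t-s)^{2\gamma}\omega_s^2\qquad\forall\,0\le s<t\le T\,.
\end{equation}
The function $g:=f+Du\,b$ satisfies $|g|\le2K$, and $u(r)=\int_r^TR_{r'-r}g_{r'}\,\d r'$ by \eqref{kolm}. Put $\tau:=t-s$ and $T':=T\wedge(t+\tau)$, and split this integral at $T'$. For $r\in[s,t]$, estimate \eqref{OU2} shows that the part over $[T',T]$ contributes at most $C\omega_s|\log\tau|$ to $\phi_r^{1/2}$. This is compatible with \eqref{gauss}, because $2\gamma<1$.

The other part contributes $|DF_r\,\sigma|_\HS$, where
\[
F_r:=\int_r^{T'}DR_{r'-r}g_{r'}\,v_r\,\d r'\,,\qquad r\in[s,T']\,.
\]
We have $\partial_rF+\mathcal L_0F=-Dg_r\,v_r$ and $F_{T'}=0$. Moreover, $|F_r|\le C\tau^{1/2}\omega_s$ by \eqref{OU1}. Let $Z$ be the Ornstein--Uhlenbeck process with $Z_s=y$. It\^o's formula for $|F_r(Z_r)|^2$ gives
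\[
\mathcal E:=\E\int_s^{T'}|DF_r(Z_r)\sigma|_\HS^2\,\d r\le2\int_s^{T'}\E\,(F_r,Dg_r\,v_r)(Z_r)\,\d r\,.
\]
We write $(F_r,Dg_r\,v_r)=D(F_r,g_r)\,v_r-(DF_r\,v_r,g_r)$. The expectation of the first term at $Z_r$ equals $DR_{r-s}[(F_r,g_r)](y)\,v_s$. By \eqref{OU1}, its modulus is at most $C(r-s)^{-1/2}\tau^{1/2}\omega_s^2$. For the second term we use $|DF_r\,v_r|\le\|v_r\|_\delta|DF_r\,\sigma|_\HS$. Therefore
\[
\mathcal E\le C\tau\omega_s^2+C\tau^{1/2}\omega_s\,\mathcal E^{1/2}\,.
\]
Thus $\mathcal E\le C\tau\omega_s^2$, and \eqref{gauss} is proved.

\step3 We transfer \eqref{gauss} to $X$. Let $\Theta(r):=\int_r^tR_{r'-r}\phi_{r'}\,\d r'$ for $r\in[s,t]$. By It\^o's formula,
\[
\E\int_s^t\phi_r(X_r)\,\d r=\E\,\Theta(s,X_s)+\E\int_s^tD\Theta(r,X_r)\,b(X_r)\,\d r\,.
\]
With $L_j:=2^{-j}(t-r)$ we have
\[
\Theta(r)=\sum_{j\ge1}R_{L_j}\Theta_j\,,\qquad\Theta_j:=\int_{r+L_j}^{r+2L_j}R_{r'-r-L_j}\phi_{r'}\,\d r'\,,
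\]
and $\|\Theta_j\|_\infty\le CL_j^{2\gamma}\omega_s^2$ by \eqref{gauss}. Since $p>\delta$, it follows from \eqref{OU1} and \eqref{eps} that
\[
|D\Theta\,b|\le C\omega_s^2\sum_{j\ge1}L_j^{2\gamma-\frac12-p-\beta}\le C\omega_s^2\,.
\]
Hence $\E\int_s^t\phi_r(X_r)\,\d r\le C(t-s)^{2\gamma}\omega_s^2$ for all $s<t$. To obtain \eqref{Qband}, cut $[0,t]$ at the points $k/\lambda$, $k\in\N$, and use $\omega_{k/\lambda}\le\lambda^\delta e^{-k}$.
\end{proof}

\subsection{Uniform estimates on the flow}
\begin{proposition}\label{prop:J}
Let $T>0$ and let $\varsigma$ satisfy \eqref{range}. There is a constant $C_{T,\varsigma}$, independent of $n$ and depending on $b$ only through $K$, such that
\[
\|J_{0,t}(x)v\|_{2,\varsigma}\le C_{T,\varsigma}\|v\|_\varsigma\qquad\forall\,t\le T\,,\quad\forall\,x,v\in H_n\,.
\]
\end{proposition}
\begin{proof}
For $T\le T_0$, taking suprema over $t\in(0,T]$, $x\in H_n$ and $v\neq0$, define
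\[
\mathfrak r(T):=\sup\frac{\|\Delta_{0,t}(x)v\|_{2,-\beta}}{t^\gamma\|v\|_p}\,,\quad
\mathfrak m(T):=\sup\frac{\|J_{0,t}(x)v\|_{2,p}}{\|v\|_p}\,,\quad
\mathfrak n(T):=\sup\frac{\|J_{0,t}(x)v\|_{2,-\beta}}{\|v\|_{-\beta}}\,.
\]
Since $b$ is Lipschitz and $\gamma<1$, these quantities are finite and $\mathfrak r(T)\to0$ as $T\to0$.

Fix $x$ and $v$. We write $X_t:=X_{0,t}(x)$ and $J_t:=J_{0,t}(x)v$, and we evaluate $J_{s,t}$ and $\Delta_{s,t}$ at $X_s$. By independence, the bounds just defined also apply to these operators acting on $\cF_s$-measurable vectors.

\step1 For $t\le T$ and $t_j:=(1-2^{-j})t$, telescoping gives
\[
J_t=e^{-tA}v+\sum_{j\ge0}e^{-(t-t_{j+1})A}\Delta_{t_j,t_{j+1}}J_{t_j}\,.
\]
Here $t-t_{j+1}=t_{j+1}-t_j=2^{-j-1}t$. Hence, by \eqref{eps},
\begin{equation}\label{m}
\mathfrak m(T)\le1+CT^\epsilon\,\mathfrak r(T/2)\,\mathfrak m(T)\,.
\end{equation}

\step2 We differentiate \eqref{kolm} in space and apply It\^o's formula to $Du(t,X_t)J_t$. This gives
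\[
A^{-\beta}\Delta_{0,T}v=\int_0^TDf_t(X_t)J_t\,\d t=Du(0,x)v+\int_0^TS_t(X_t,J_t)\,\d W_t\,.
\]
By \eqref{D1} and Lemma~\ref{lem:sum}, $|Du(0,x)v|\le CT^\gamma\|v\|_p$. The $L^2(\Omega)$ norm of the stochastic integral is $[J]$, where $[\,\cdot\,]$ is the seminorm
\[
[V]:=\Big(\E\int_0^T|S_t(X_t,V_t)|_\HS^2\,\d t\Big)^{1/2}.
\]

Let $\tau_i:=2^{-i}T$, and define
\[
J^i_t:=e^{-(t-s)A}J_s\qquad\text{for }s\in\tau_i\N\,,\ t\in[s,s+\tau_i)\,.
\]
Then $J^i\to J$ uniformly on $\Omega\times[0,T)$, and $[J^0]=\cQ_{0,T}(x,v)\le CT^\gamma\|v\|_p$. Let $i\ge1$. On $[s,s+\tau_i)$, the difference $J^i-J^{i-1}$ vanishes if $s/\tau_i$ is even. If $s/\tau_i$ is odd, it equals $e^{-(t-s)A}w_s$, where $w_s:=\Delta_{s-\tau_i,s}J_{s-\tau_i}$ is $\cF_s$-measurable and
\[
\|w_s\|_{2,-\beta}\le\tau_i^\gamma\,\mathfrak r(T/2)\,\mathfrak m(T)\|v\|_p\,.
\]
We condition on $\cF_s$ and use Proposition~\ref{prop:Q} on each of these $2^{i-1}$ intervals. We obtain
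\[
[J^i-J^{i-1}]\le C2^{i/2}\ell_i^\epsilon\tau_i^\gamma\,\mathfrak r(T/2)\,\mathfrak m(T)\|v\|_p\,,
\]
where $\ell_i=T$ if $\theta>0$ and $\ell_i=\tau_i$ if $\theta=0$. In the first case $\gamma>\frac12$, and in the second $\gamma+\epsilon>\frac12$. So in both cases $\sum_i2^{i/2}\ell_i^\epsilon\tau_i^\gamma\le CT^{\gamma+\epsilon}$. The same argument applies to every smaller horizon, and therefore
\begin{equation}\label{r}
\mathfrak r(T)\le C+CT^\epsilon\,\mathfrak r(T/2)\,\mathfrak m(T)\,.
\end{equation}

\step3 Let $C_1\ge1$ be a constant for which \eqref{m} and \eqref{r} hold, and choose $T_1\le T_0$ with $4C_1^2T_1^\epsilon\le1$. Suppose that $T\le T_1$ and $\mathfrak r(T/2)\le2C_1$. Then \eqref{m} gives $\mathfrak m(T)\le2$, and \eqref{r} gives $\mathfrak r(T)\le2C_1$. Since $\mathfrak r(0^+)=0$, induction over dyadic scales shows that $\mathfrak r(T_1)\le2C_1$ and $\mathfrak m(T_1)\le2$.

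Next, for $t\le T\le T_1$ and $t_j:=2^{-j}t$, telescoping gives
\[
J_t=e^{-tA}v+\sum_{j\ge0}J_{t_j,t}\,\Delta_{t_{j+1},t_j}\,e^{-t_{j+1}A}v\,.
\]
By \eqref{eps}, $\mathfrak n(T)\le1+CT^\epsilon\mathfrak n(T)$. After decreasing $T_1$, we have $\mathfrak n(T_1)\le2$. The flow property now proves the proposition for $\varsigma=p$ and $\varsigma=-\beta$, for every $T>0$.

Finally, $p$ can be taken arbitrarily close to $\frac{1+\theta}2-\beta$. Also, $\beta$ can be replaced by any $\beta'\in[\beta,\frac{1+\theta}2-a)$, since this preserves \eqref{S} and changes the size of $b$ by a constant factor. Thus the estimate holds for exponents arbitrarily close to either end of \eqref{range}. Interpolation between weighted $L^2$ spaces \cite{SW} gives the exponents in between.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $Y$ be an adapted $H_n$-valued process satisfying
\[
\d Y=(-AY+b(Y)+\mathsf r_t)\,\d t+\sigma\,\d W\,,\qquad Y_0=x\,,
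\]
with $\mathsf r$ bounded and progressively measurable. Then, for every stopping time $\tau$ and every $t\le T$,
\[
\big\|1_{\{t\le\tau\}}(Y_t-X_{0,t}(x))\big\|_{2,-\beta}\le C_{T,-\beta}\int_0^t\big\|1_{\{s\le\tau\}}\mathsf r_s\big\|_{2,-\beta}\,\d s\,.
\]
\end{lemma}
\begin{proof}
After subtracting $\sigma W$, the equations for $X$ and $Y$ are random ordinary differential equations. Hence $s\mapsto X_{s,t}(Y_s)$ is absolutely continuous, and the Alekseev--Gr\"obner formula
\[
Y_t-X_{0,t}(x)=\int_0^tJ_{s,t}(Y_s)\,\mathsf r_s\,\d s
\]
holds path by path. Now use $1_{\{t\le\tau\}}\le1_{\{s\le\tau\}}$, condition on $\cF_s$, and apply Proposition~\ref{prop:J}.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}
\subsection{Finite dimensional approximation}
Assume \ref{H1}, \ref{H2} and \eqref{S}, and let $B$ have size $K$. Fix $T>0$ and a finite set $H_0\subset H$. Let $\cY$ be the class of all processes, on any filtered probability space, of the form
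\begin{equation}\label{class}
Y_t=e^{-tA}x+\int_0^te^{-(t-s)A}\mathfrak b_s\,\d s+W_A(t)\,,\qquad t\in[0,T]\,,
\end{equation}
where $x\in H_0$ and $\mathfrak b$ is progressively measurable with $\|\mathfrak b_s\|_{-\beta}\le K$. Since $\alpha+\beta<1$, the integral term is continuous in $D(A^\alpha)$. We denote by $\|\cdot\|_*$ the norm of $L^2(\Omega\times(0,T);D(A^{-\beta}))$.

\begin{lemma}\label{lem:approx}
There are $b_n\in C_b^\infty(H_n;H_n)$, each of size $K$, such that the maps $B_n:=b_n\circ P_n$ satisfy
\[
\varepsilon_n:=\sup_{Y\in\cY}\|B_n(Y)-B(Y)\|_*\to0\,.
\]
\end{lemma}
\begin{proof}
Write $Z^x_t:=e^{-tA}x+W_A(t)$.

\emph{Case $\theta>0$.} Let $b_n$ be the convolution of $P_nB|_{H_n}$ with a smooth probability density supported in $\{z\in H_n:\|z\|_\alpha\le1/n\}$. The maps $B_n$ are equicontinuous and converge pointwise to $B$. Hence they converge uniformly on compact subsets of $D(A^\alpha)$.

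The integral term in \eqref{class} is uniformly bounded in $D(A^{\alpha'})$ for $\alpha<\alpha'<1-\beta$. It therefore stays in a fixed compact set $\mathcal K\subset D(A^\alpha)$. By dominated convergence,
\[
\varepsilon_n^2\le\sum_{x\in H_0}\E\int_0^T\sup_{y\in\mathcal K}\|(B_n-B)(Z^x_t+y)\|_{-\beta}^2\,\d t\to0\,.
\]

\emph{Case $\theta=0$.} Here $\beta+\delta<\frac12$, and we use the time shift of \cite{MRS}. Fix $t\in(0,T]$. The substitution $s=2r-t$ gives
\[
\int_0^te^{-(t-s)A}\mathfrak b_s\,\d s=\int_{t/2}^te^{-(t-r)A}A^{-\delta}k_r\,\d r\,,\qquad
k_r:=2A^\delta e^{-(t-r)A}\mathfrak b_{2r-t}\,.
\]
The process $k$ is progressively measurable, and $|k_r|\le C(t-r)^{-\max\{0,\beta+\delta\}}$. So $\int_{t/2}^t|k_r|^2\,\d r$ is bounded by a constant independent of $t$ and $Y$. Girsanov's theorem and the Cauchy--Schwarz inequality yield
\[
\E\,\varphi(Y_t)\le C\big(\E\,\varphi(Z^x_t)^2\big)^{1/2}\qquad\text{for all Borel }\varphi\ge0\,.
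\]
Consequently $\varepsilon_n\le C\|B_n-B\|_{L^4(\mathsf m;D(A^{-\beta}))}$, where $\mathsf m:=\sum_{x\in H_0}\int_0^T\operatorname{Law}(Z^x_t)\,\d t$.

Consider the conditional expectations of $P_nB$ given $P_n$, under the normalisation of $\mathsf m$. They are bounded by $K$, and they converge to $B$ in $L^4(\mathsf m;D(A^{-\beta}))$ by the martingale convergence theorem. The image of $\mathsf m$ under $P_n$ is absolutely continuous with respect to Lebesgue measure. Hence we may take for $b_n$ a sufficiently fine mollification of the $n$-th conditional expectation.
\end{proof}

Let $X^{n,x}$ be the solution of \eqref{SDEn} with drift $b_n$ and initial datum $P_nx$. It is a measurable function of $W$. If $Y$ is given by \eqref{class}, then $P_nY$ satisfies the assumption of Lemma~\ref{lem:comp} with $\mathsf r=P_n(\mathfrak b-B_n(Y))$. Hence, for $t\le T$ and every stopping time $\tau$,
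\begin{equation}\label{key}
\big\|1_{\{t\le\tau\}}(P_nY_t-X^{n,x}_t)\big\|_{2,-\beta}\le C\big\|1_{[0,\tau]}(\mathfrak b-B_n(Y))\big\|_*\,,
\end{equation}
with $C$ independent of $n$.

\subsection{Uniqueness and continuous dependence}
\begin{proof}[Proof of Theorem~\ref{th:1}]
\step1 Let $B\in\cC^\theta_b$ and $x\in H$. Every solution $X$ belongs to $\cY$, with $H_0=\{x\}$ and $\mathfrak b=B(X)$. So \eqref{key} with $\tau=\infty$ gives
\begin{equation}\label{conv}
\|P_nX_t-X^{n,x}_t\|_{2,-\beta}\le C\varepsilon_n\to0\qquad\forall\,t\le T\,.
\end{equation}
The approximations $b_n$ do not depend on the solution. Hence $X_t$ is determined almost surely by $W$, and the finite-dimensional distributions of $X$ are the limits of those of $X^{n,x}$. Since the paths are continuous and $T$ is arbitrary, pathwise and weak uniqueness follow.

\step2 Let $B\in\cC^\theta_{\rm loc}$ and $x\in D(A^\alpha)$. For $N>\|x\|_\alpha$, let $\Pi_N$ be the nearest-point projection onto the closed ball of radius $N$ in $D(A^\alpha)$. Then $B^N:=B\circ\Pi_N\in\cC^\theta_b$, and we apply Lemma~\ref{lem:approx} to $B^N$.

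Let $X$ be a solution of \eqref{SDE}, and let $\tau_N:=\inf\{t:\|X_t\|_\alpha\ge N\}$. Define $Y$ by \eqref{class} with $\mathfrak b=B^N(X)$. On $[0,\tau_N]$ we have $Y=X$ and $\mathfrak b=B^N(Y)$. By \eqref{key},
\[
\big\|1_{\{t\le\tau_N\}}(P_nX_t-X^{n,x}_t)\big\|_{2,-\beta}\le C\varepsilon_n\,,
\]
where $X^{n,x}$, $C$ and $\varepsilon_n$ depend on $N$ but not on $X$.

Let $X'$ be a second solution, with stopping times $\tau'_N$. If the noise is the same, then $X_t=X'_t$ almost surely on $\{t\le\tau_N\wedge\tau_N'\}$. In general, let $\psi$ be a bounded Lipschitz function of finitely many values in $D(A^{-\beta})$ of a path on $[0,T]$. Letting $n\to\infty$ gives
\[
|\E\psi(X)-\E\psi(X')|\le2\|\psi\|_\infty\big(\P(\tau_N<T)+\P(\tau'_N<T)\big)\,.
\]
Since $\tau_N,\tau'_N\to\infty$ almost surely, both kinds of uniqueness follow.

\step3 We prove existence for $B\in\cC^\theta_b$, working with the augmented filtration of $W$. Let $Y^n:=X^{n,x}+(I-P_n)(e^{-\cdot A}x+W_A)$. This process belongs to $\cY$, with drift $\mathfrak b^n:=B_n(Y^n)$. Lemma~\ref{lem:approx} gives
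\begin{equation}\label{cauchy}
\|\mathfrak b^n-B_j(Y^n)\|_*\le\varepsilon_n+\varepsilon_j\qquad\forall\,j,n\,.
\end{equation}
By \eqref{key}, $\|P_k(Y^n_t-Y^k_t)\|_{2,-\beta}\le C(\varepsilon_n+\varepsilon_k)$. Thus, for fixed $j$, the sequence $(P_jY^n)_n$ is Cauchy for $\|\cdot\|_*$. So is $(B_j(Y^n))_n$, because $b_j$ is Lipschitz.

By \eqref{cauchy}, $(\mathfrak b^n)_n$ is also Cauchy. Let $\mathfrak b$ be its limit, and let $Y\in\cY$ be the corresponding process \eqref{class}. Then $P_jY^n\to P_jY$ for every $j$, so \eqref{cauchy} gives $\|\mathfrak b-B_j(Y)\|_*\le\varepsilon_j$. Therefore $\|\mathfrak b-B(Y)\|_*\le2\varepsilon_j\to0$, and $Y$ is a strong solution on $[0,T]$. By Step~1, the solutions obtained for different $T$ are consistent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
Take $H_0=\{x,y\}$. We integrate the estimate of Proposition~\ref{prop:J} along the segment from $P_ny$ to $P_nx$, and obtain
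\[
\|X^{n,x}_t-X^{n,y}_t\|_{2,\varsigma}\le C_{T,\varsigma}\|x-y\|_\varsigma\,.
\]
By \eqref{conv}, every coordinate of $X^{n,x}_t-X^{n,y}_t$ converges in $L^2(\Omega)$ to the corresponding coordinate of $X_t-Y_t$. Fatou's lemma concludes the proof.
\end{proof}

\subsection{Non-uniqueness}
\begin{proof}[Proof of Theorem~\ref{th:3}]
The failure of \eqref{S} means that
\begin{equation}\label{fail}
\tfrac12-\delta-\beta\le-\theta h\,.
\end{equation}
By the assumption on the spectrum, there is $\Lambda>1$ such that every interval $[r,\Lambda r)$ with $r\ge\lambda_1$ contains at least two eigenvalues, counted with multiplicity. Fix $M:=\max\{30,\lambda_1\}$ and an integer $q\ge90\Lambda M$. For $j\ge0$, choose two distinct basis vectors $\mathsf e_j,\mathsf e'_j$ whose eigenvalues $\mu_j,\mu'_j$ lie in $[Mq^j,\Lambda Mq^j)$. Define
\[
\xi_j(x):=\mu_j^{\frac12+\delta}(x,\mathsf e_j)\,,\qquad\xi'_j(x):=(\mu_j')^{\frac12+\delta}(x,\mathsf e'_j)\,.
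\]
The processes $z_j:=\xi_j(W_A)$ and $z'_j:=\xi'_j(W_A)$ are independent. Each has the form $\sqrt\mu\int_0^te^{-\mu(t-s)}\,\d w_s$, where $w$ is a Brownian motion and $\mu$ is the corresponding eigenvalue.

\step1 \emph{The drift.} Let $R>0$ and $m\in\N$ be parameters, to be fixed in Step~4. Set $K:=2R+2$ and $\varphi(r):=\max\{-1,\min\{r,1\}\}$. If $\theta>0$, let $\chi_j\equiv1$. If $\theta=0$, let $\chi_j$ be the indicator function of the set
\[
\big\{x:\ j<\inf\{i\ge0:|\xi'_i(x)|>R\}\le j+m\big\}\,,
\]
so that $\sum_j\chi_j\le m$. Define
\[
B(x):=K\sum_{j\ge0}\mu_j^{\frac12-\delta}\chi_j(x)\,\varphi(\xi_{j+1}(x))\,\mathsf e_j\,.
\]
By \eqref{fail}, $\|B(x)\|_{-\beta}^2\le K^2\sum_j\mu_j^{-2\theta h}\chi_j(x)$, which is bounded in both cases. If $\theta>0$ and $r:=\|x-y\|_\alpha$, then
\[
\|B(x)-B(y)\|_{-\beta}^2\le K^2\sum_{j\ge0}\mu_j^{-2\theta h}\min\{2,\mu_{j+1}^hr\}^2\le Cr^{2\theta}\,,
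\]
as one sees by splitting the geometric sum at $\mu_{j+1}^hr=1$. Hence $B\in\cC^\theta_b$.

\step2 \emph{Two solutions.} Write $\chi_j(s):=\chi_j(W_A(s))$. For $n\ge1$, set $y^n_n\equiv1$ and define, for $j=n-1,\dots,0$,
\begin{equation}\label{chain}
y^n_j(t):=z_j(t)+K\int_0^t\mu_je^{-\mu_j(t-s)}\chi_j(s)\,\varphi(y^n_{j+1}(s))\,\d s\,.
\end{equation}
We have $|y^n_j-z_j|\le K$ for $j<n$. Since $\varphi$ is nondecreasing and $\varphi\le1$, the sequence $(y^n_j)_{n>j}$ is nonincreasing. Its limit $y^+_j$ satisfies \eqref{chain} for every $j\geq0$. Set
\[
X^+:=W_A+\sum_{j\ge0}\mu_j^{-\frac12-\delta}(y^+_j-z_j)\,\mathsf e_j\,.
\]
Since $\sum_j\mu_j^{-h}<\infty$, this series converges uniformly in $D(A^\alpha)$, and the integral in the mild formula converges absolutely in $D(A^\alpha)$. Moreover, $\xi_j(X^+)=y_j^+$ and $\chi_j(X^+)=\chi_j(W_A)$. Thus $X^+$ is a strong solution of \eqref{SDE} with $x=0$. Starting from $y^n_n\equiv-1$ instead, we obtain in the same way a strong solution $X^-$.

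\step3 \emph{Propagation of the sign.} A \emph{window of level $j$} is an interval $I=[kq^{-j},(k+1)q^{-j}]\subset[0,1]$ with $k$ an integer. Its \emph{children} are the $q$ windows of level $j+1$ that it contains. We denote by $I^*$ the last nine tenths of $I$. Consider the following properties of a window $I$ of level $j$:
\begin{enumerate}[label=(P\arabic*)]
\item $|z_j|\le R$ on $I$;
\item $|z'_j|\le R$ on $I$;
\item the set $\{t\in I:|z'_i(t)|\le R\text{ for all }j<i\le j+m\}$ has measure at most $|I|/q$.
\end{enumerate}
Fix $n$. Every window of level $n$ is called \emph{sound}. A window of level $j<n$ is called sound if it satisfies (P1)--(P3) and has at most seven unsound children.

We claim that, if $I$ is a sound window of level $j$ and $|z'_i|\le R$ on $I$ for all $i<j$, then $y^n_j\ge1$ on $I^*$.

This is clear for $j=n$, and we argue by backward induction. Let $j<n$ and $t\in I^*$. By (P2), the induction hypothesis applies to the sound children of $I$. Also by (P2), $\chi_j=1$ on $I$ outside the set in (P3).

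Let $\pi$ be the probability measure $\mu_je^{-\mu_j(t-s)}\,\d s$ on $(-\infty,t]$. Its density is increasing and at most $\Lambda M/|I|$. In particular, every set of measure at most $|I|/q$ has $\pi$-mass at most $\frac1{90}$. We have $\chi_j\varphi(y^n_{j+1})=1$ outside the following sets:
\begin{itemize}
\item the times before $I$, of mass at most $e^{-M/10}<\frac1{20}$;
\item the first tenths of the children that end before $t$, of mass at most $\frac1{10}$;
\item the child containing $t$, the unsound children, and the set in (P3), of total mass at most $\frac9{90}$.
\end{itemize}
These masses add up to at most $\frac14$. So \eqref{chain} and (P1) give $y^n_j(t)\ge-R+K(\frac34-\frac14)=1$, which proves the claim.

\step4 \emph{Choice of the parameters.} Let $\eta:=1/(2q^2)$ and $\eta_0:=(\eta/6)^4$. We choose $R$ and $m$ so that, for each of (P1)--(P3), every level $j$ and every set $\mathcal S$ of windows of level $j$,
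\begin{equation}\label{prod}
\P(\text{the property fails for all }I\in\mathcal S)\le\eta_0^{\#\mathcal S}\,.
\end{equation}

Let $I_0,I_1,\dots$ be the windows of level $j$, in increasing order. Let $\zeta_l$ be the supremum over $I_l$ of the modulus of the process $z_j$ restarted from $0$ at the left endpoint of $I_l$. The variables $\zeta_l$ are independent. By scaling, $\E e^{\zeta_l}\le C_0$ for a constant $C_0\geq1$ depending only on $\Lambda M$. Moreover,
\[
\sup_{I_k}|z_j|\le\zeta_k+\sum_{l<k}e^{-M(k-1-l)}\zeta_l\,.
\]
Hence $\sum_{I\in\mathcal S}\sup_I|z_j|\le\sum_lc_l\zeta_l$, with deterministic weights $c_l\in[0,3]$ such that $\sum_lc_l\le3\,\#\mathcal S$. By Jensen's inequality, $\E\exp(\frac13\sum_lc_l\zeta_l)\le C_0^{\#\mathcal S}$. So for (P1) the probability in \eqref{prod} is at most $(C_0e^{-R/3})^{\#\mathcal S}$. The same holds for (P2). We fix $R$ with $C_0e^{-R/3}\le\eta_0$.

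For (P3), let $t_0$ be the left endpoint of $I$, and let $t\ge t_0+|I|/(2q)$. Given $\cF_{t_0}$, the variables $z'_i(t)$ with $i>j$ are independent and Gaussian, with variance at least $\frac12(1-e^{-M})\ge\frac14$. Each of them lies in $[-R,R]$ with conditional probability at most $\varpi:=\P(|N(0,1)|\le2R)<1$. If (P3) fails, then the set in (P3) contains a set of such times $t$ of measure at least $|I|/(2q)$. By Markov's inequality,
\[
\P(\text{(P3) fails for }I\mid\cF_{t_0})\le2q\varpi^m\,.
\]
We fix $m$ with $2q\varpi^m\le\eta_0$. Successive conditioning then gives \eqref{prod}.

\step5 \emph{Conclusion.} We show by backward induction on $j\le n$ that
\[
\P(\text{all }I\in\mathcal S\text{ are unsound})\le\eta^{\#\mathcal S}
\]
for every set $\mathcal S$ of windows of level $j$. This is trivial for $j=n$.

For $j<n$, an unsound window violates one of (P1)--(P3) or has at least eight unsound children. By the induction hypothesis, the last alternative holds for $k$ given windows with probability at most $(q^8\eta^8)^k$. We sum over all ways of assigning one of the four alternatives to each window of $\mathcal S$. By H\"older's inequality with four factors and \eqref{prod}, the probability in question is at most
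\[
\big(3\eta_0^{1/4}+q^2\eta^2\big)^{\#\mathcal S}=\eta^{\#\mathcal S}\,.
\]

In particular, the window $[0,1]$ is sound with probability at least $1-\eta$. By Step~3, $\P(y^n_0(1)\ge1)\ge1-\eta$ for every $n$. Letting $n\to\infty$, we find $\P(\xi_0(X^+_1)\ge1)\ge1-\eta$. The same argument gives $\P(\xi_0(X^-_1)\le-1)\ge1-\eta$. Since $\eta<\frac12$, the laws of $X_1^+$ and $X_1^-$ differ.
\end{proof}

\section{Examples}\label{sec:ex}
Let $\mathcal O\subset\R^d$ be a smooth bounded domain, and let $A_D$ be the negative Dirichlet Laplacian on $L^2(\mathcal O)$. Its eigenvalues satisfy $\lambda_k\asymp k^{2/d}$. Thus, for $A=A_D^\varkappa$ with $\varkappa>0$, the continuity in \ref{H2} is equivalent to $h>\frac d{4\varkappa}$. The spectral assumption of Theorem~\ref{th:3} is also satisfied.

\subsection{Heat equations with perturbations}
Let $A=A_D^\varkappa$, and let $B:D(A_D^\mu)\to D(A_D^{-\nu})$ be locally $\theta$-H\"older continuous, with $\mu,\nu\ge0$. Then $\alpha=\mu/\varkappa$ and $\beta=\nu/\varkappa$. Some $\delta$ satisfies both \ref{H2} and \eqref{S} if and only if
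\[
\varkappa>\mu+\nu+(1-\theta)\tfrac d4\,.
\]
If this inequality fails, then for every $\delta$ allowed by \ref{H2} there is a drift without uniqueness. The corresponding sufficient condition in \cite{ABOS} has $2-\theta$ in place of $1-\theta$.

The next table gives the threshold that $\theta$ must exceed when $\varkappa=1$ and $\mu=\nu=0$. A dash means that no $\theta$ is covered, and ``Borel'' means that $\theta=0$ is allowed.
\[
\begin{array}{lccccccc}
\toprule
d&1,2&3&4&5&6&7&\ge8\\
\midrule
\text{\cite{ABOS}}&0&2/3&-&-&-&-&-\\
\text{\cite{ABGS}}&0&1/3&1/2&1/2&1/\sqrt2&\sqrt3/2&-\\
\text{Theorems \ref{th:1} and \ref{th:3}}&\text{Borel}&\text{Borel}&0&1/5&1/3&3/7&1-4/d\\
\bottomrule
\end{array}
\]

\subsection{Burgers-type equations}
Let $d=1$, $A=A_D$ and $\alpha=\delta=0$. Consider $B=A^\beta F$, where $F:H\to H$ is locally $\theta$-H\"older continuous. Pathwise uniqueness holds for all such $F$ if and only if $\beta<\frac{1+\theta}2$.

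For $\beta=\frac12$ and $\theta>0$, this upgrades the weak uniqueness of \cite{Pri} to pathwise uniqueness, with no restriction on the size of $F$. For $\beta=\frac12$ and $F$ bounded and Borel, uniqueness in law can fail. The criterion also settles, for H\"older drifts, the case $\beta>\frac12$, which is recorded as open in the introduction of \cite{BOS}.

\subsection{Navier--Stokes equations with perturbations}
Let $d=3$, and let $A$ be the Stokes operator on the space of solenoidal $L^2$ vector fields, so that $\lambda_k\asymp k^{2/3}$. By the embeddings $D(A^{1/2})\subset L^6$ and $D(A^{1/4})\subset L^3$, the convective term is locally Lipschitz from $D(A^{1/2})$ to $D(A^{-1/4})$. Add to it any locally $\theta$-H\"older continuous map between these two spaces.

With $\alpha=\frac12$ and $\beta=\frac14$ we have $h=\delta$. Hence Theorem~\ref{th:1} gives pathwise uniqueness among solutions with continuous paths in $D(A^{1/2})$ whenever
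\[
\frac34<\delta<\frac1{4(1-\theta)}\,.
\]
This range is nonempty for $\theta>\frac23$. In \cite{ABOS}, the same class of initial data requires a dissipation $A^\varkappa$ with $\varkappa>\frac32$. No claim of global existence is made in this example.

\begin{thebibliography}{99}
\bibitem{ABOS} D.~Addona, D.~A.~Bignamini, C.~Orrieri and L.~Scarpa, \emph{Pathwise uniqueness by noise for singular stochastic PDEs}, arXiv:2512.17736.
\bibitem{ABGS} L.~Anzeletti, O.~Butkovsky, M.~Gerencs\'er and A.~Shaposhnikov, \emph{Uniqueness for stochastic differential equations in Hilbert spaces with irregular drift}, arXiv:2512.25003, version of February 2026.
\bibitem{BOS} F.~Bertacco, C.~Orrieri and L.~Scarpa, \emph{Weak uniqueness by noise for singular stochastic PDEs}, arXiv:2308.01642.
\bibitem{CM} P.-\'E.~Chaudru de Raynal and S.~Menozzi, \emph{Regularization effects of a noise propagating through a chain of differential equations: an almost sharp result}, Trans. Amer. Math. Soc. 375 (2022).
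\bibitem{DF} G.~Da Prato and F.~Flandoli, \emph{Pathwise uniqueness for a class of SDE in Hilbert spaces and applications}, J. Funct. Anal. 259 (2010).
\bibitem{DFPR} G.~Da Prato, F.~Flandoli, E.~Priola and M.~R\"ockner, \emph{Strong uniqueness for stochastic evolution equations in Hilbert spaces perturbed by a bounded measurable drift}, Ann. Probab. 41 (2013).
\bibitem{DFPR2} G.~Da Prato, F.~Flandoli, E.~Priola and M.~R\"ockner, \emph{Strong uniqueness for stochastic evolution equations with unbounded measurable drift term}, J. Theoret. Probab. 28 (2015).
\bibitem{DZ} G.~Da Prato and J.~Zabczyk, \emph{Stochastic Equations in Infinite Dimensions}, 2nd ed., Cambridge University Press, 2014.
\bibitem{FGP} F.~Flandoli, M.~Gubinelli and E.~Priola, \emph{Well-posedness of the transport equation by stochastic perturbation}, Invent. Math. 180 (2010).
\bibitem{HR} E.~Hess-Childs and K.~Rowan, \emph{Sharp pathwise nonuniqueness for additive SDEs}, arXiv:2604.23883.
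\bibitem{KP} N.~V.~Krylov and E.~Priola, \emph{Poisson stochastic process and basic Schauder and Sobolev estimates in the theory of parabolic equations}, Arch. Ration. Mech. Anal. 225 (2017).
\bibitem{Le} K.~L\^e, \emph{A stochastic sewing lemma and applications}, Electron. J. Probab. 25 (2020).
\bibitem{MRS} J.~C.~Mattingly, M.~Romito and L.~Su, \emph{The Gaussian structure of the singular stochastic Burgers equation}, arXiv:2104.07492.
\bibitem{vN} J.~von Neumann, \emph{Probabilistic logics and the synthesis of reliable organisms from unreliable components}, in Automata Studies, Princeton University Press, 1956.
\bibitem{Pri} E.~Priola, \emph{An optimal regularity result for Kolmogorov equations and weak uniqueness for some critical SPDEs}, Ann. Probab. 49 (2021); correction, arXiv:2210.07096.
\bibitem{PW} E.~Priola and F.-Y.~Wang, \emph{Gradient estimates for diffusion semigroups with singular coefficients}, J. Funct. Anal. 236 (2006).
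\bibitem{SW} E.~M.~Stein and G.~Weiss, \emph{Interpolation of operators with change of measures}, Trans. Amer. Math. Soc. 87 (1958).
\bibitem{Ver} A.~Yu.~Veretennikov, \emph{Strong solutions and explicit formulas for solutions of stochastic integral equations}, Mat. Sb. 111 (1980).
\bibitem{Zv} A.~K.~Zvonkin, \emph{A transformation of the phase space of a diffusion process that will remove the drift}, Mat. Sb. 93 (1974).
\end{thebibliography}

\end{document}
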